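\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,stmaryrd,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
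\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\et}{\textup{\'et}}

\begin{document}

\title{On the failure of deformation of perfectoid purity in Gorenstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a complete normal Gorenstein local domain $R$ of mixed characteristic $(0,p)$ which is not perfectoid pure, although $R/\pi R$ is an $F$-pure normal domain for some $\pi\neq0$. When $p=2$ one can take $\pi=p$, which disproves a conjecture of Baily, Dovgodko, Simpson and Westbrook. We deduce, for every $p$, that the absolute integral closure of a non-excellent Gorenstein local domain of mixed characteristic need not be Cohen--Macaulay. In the other direction, we show that $F$-purity does lift to perfectoid purity in Gorenstein rings of embedding codimension at most three.
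\end{abstract}

\maketitle

\section{Introduction}

A local ring $R$ of residue characteristic $p>0$ is \emph{perfectoid pure} if it admits a pure map to a perfectoid ring \cite{BMP24}. In characteristic $p$ this is $F$-purity, and Fedder proved that $F$-purity \emph{deforms} in Gorenstein rings: it passes from $R/fR$ to $R$ when $f$ is a nonzero divisor \cite{Fed83}. Perfectoid purity deforms in complete intersections by \cite[Theorem 6.6]{BMP24}. That theorem has been extended to quasi-$F$-split special fibers \cite[Theorem A]{Yos25} and to pairs \cite{CFM26}, in both cases for complete intersections.

This article decides whether the Gorenstein hypothesis is enough in mixed characteristic. Baily, Dovgodko, Simpson and Westbrook expected that it is, and they formulated the following statements \cite[Conjectures 1.1--1.3]{BDSW25}. In each of them $(R,\fm)$ is a Gorenstein local ring of mixed characteristic $(0,p)$.

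\begin{conjecture}\label{conj:pure}
If $R$ is complete and $R/pR$ is an $F$-pure domain, then $R$ is perfectoid pure.
\end{conjecture}

\begin{conjecture}\label{conj:CM}
If $R$ is a domain, excellent or not, then its absolute integral closure satisfies $H^i_\fm(R^+)=0$ for $i<\dim R$.
\end{conjecture}

\begin{conjecture}\label{conj:WFR}
The ring $R$ is perfectoid pure whenever $R/pR$ is analytically irreducible and weakly $F$-regular.
\end{conjecture}

Their main theorem says that Conjecture \ref{conj:CM} implies Conjecture \ref{conj:pure}, and they also show that Conjectures \ref{conj:pure} and \ref{conj:WFR} are equivalent. We prove that all three are false.

\begin{Theoremx}[= Theorem \ref{thm:example}]\label{thm:A}
For every prime $p$ there are a complete normal Gorenstein local domain $R$ of mixed characteristic $(0,p)$ and dimension $4$, and an element $\pi\neq0$, such that $R/\pi R$ is an $F$-pure normal domain and $R$ is not perfectoid pure. For $p=2$ there is such a ring of dimension $7$ with $\pi=2$.
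\end{Theoremx}

Thus perfectoid purity fails to deform in Gorenstein domains for every $p$, and Conjecture \ref{conj:pure} fails for $p=2$. The hypothesis of the main theorem of \cite{BDSW25} turns out to hold for no prime at all.

\begin{Theoremx}[= Theorem \ref{thm:nonexcellent}]\label{thm:B}
For every prime $p$ there is a normal Gorenstein local domain $(D,\fm_D)$ of mixed characteristic $(0,p)$ and dimension $d=5$ with $H^{d-1}_{\fm_D}(D^+)\neq0$. It is neither a splinter nor perfectoid pure, although $D/\pi D$ is weakly $F$-regular and analytically normal for some $\pi\neq0$. For $p=2$ there is such a ring with $d=8$ and $\pi=2$.
\end{Theoremx}

Bhatt proved the vanishing in Conjecture \ref{conj:CM} for all excellent local domains \cite[Theorem 1.1]{Bha21}. In characteristic $p$ it holds for every local domain which is a quotient of a Gorenstein, or even Cohen--Macaulay, local ring \cite{HL07,Quy16}. Theorem \ref{thm:B} shows that these extensions have no mixed characteristic analogue, a question raised in \cite[Question 5.3]{Bha21}.

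The strategy of \cite{BDSW25} can still be made to work if the non-excellent subring used there is replaced by a complete ring mapping onto $R$. This proves Conjecture \ref{conj:pure} unconditionally for a class of rings larger than the complete intersections.

\begin{Theoremx}[= Theorem \ref{thm:positive}, Corollary \ref{cor:codim3}]\label{thm:C}
Let $R$ be a Gorenstein local ring and $f$ a nonzero divisor such that $R/fR$ is an $F$-pure local ring of characteristic $p$. Then $R$ is perfectoid pure in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\widehat R$ is the quotient by a regular sequence of a complete local domain $Q$ of mixed characteristic such that $Q/pQ$ is a splinter;
\item $\edim R-\dim R\leq3$.
\end{enumerate}
\end{Theoremx}

We outline the proof of Theorem \ref{thm:A}. Let $X_0$ be an ordinary quartic K3 surface over $k=\overline{\F}_p$, let $N>1$ be a power of $p$, and let $\zeta$ be a primitive $N$th root of unity. A generator of $H^2(X_0,\cO_{X_0})$ comes from an \'etale class $x\in H^2(X_0,\Z/N)$. We show the following.
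\begin{enumerate}[label=(\alph*)]
\item There is a lift $X$ of $X_0$ over $W(k)[\zeta]$ on which the obstruction to lifting $\cO(1)$ is $\zeta^x$. In particular $\cO(N)$ lifts to a line bundle $L$.
\item The class $x$ dies on the generic fiber of the punctured cone over $(X,L)$.
\item An \'etale class which dies on the generic fiber becomes almost zero in the coherent cohomology of every perfectoid algebra.
\end{enumerate}
For $N>2$, (c) is incompatible with perfectoid purity of the cone. For $N=2$ the base is unramified, and we reach a contradiction on the product of two copies of the cone.

The geometric ingredients have precedents. The lifts in (a) are those at which one of the canonical coordinates of Deligne--Illusie and Nygaard \cite{Del81,Nyg83} is a root of unity, though we construct them directly. For line bundles which become $p$-divisible only after specialization, see \cite{MP12}. Maps $\Z/p\to\mu_p$ which degenerate on the special fiber are used in \cite[Section 2]{BMS18}, and Li and Liu \cite{LL22} use them to produce \'etale classes dying on the generic fiber. The passage from Theorem \ref{thm:A} to Theorem \ref{thm:B} follows the method of \cite{BDSW25}, which builds on \cite{Hei93,LR01,DJLPR07}.

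We do not settle Conjectures \ref{conj:pure} and \ref{conj:WFR} for odd $p$: in those examples $p\in\pi^2R$, so $R/pR$ is not reduced.

\subsection*{Some conventions}
Local rings are noetherian, while quasi-local rings need not be. We write $\edim$ for embedding dimension. Cohomology with coefficients in $\Z/M$ is \'etale cohomology. If $V$ is open in $\Spec A$ and $E$ is an $A$-module, then $H^i(V,E)$ is the cohomology of the associated quasi-coherent sheaf. Throughout,
\[
k=\overline{\F}_p,\qquad N=p^m>1,\qquad O=W(k)[\zeta],\qquad \pi=1-\zeta,
\]
where $\zeta$ is a primitive $N$th root of unity. The ring $O$ is a complete discrete valuation ring with uniformizer $\pi$, in which $p$ has valuation $p^{m-1}(p-1)$. If $N=2$ then $O=W(k)$ and $\pi=2$.

\section{Preliminaries}

A ring map $R\to B$ is \emph{pure} if $E\to E\otimes_RB$ is injective for every $R$-module $E$. If $(R,\fm)$ is Gorenstein of dimension $d$, it suffices to test $E=H^d_\fm(R)$ \cite[Lemma 2.1(e)]{HH95}. A ring of characteristic $p$ is \emph{$F$-pure} if its Frobenius map is pure; in such a ring $a^q\in I^{[q]}$ implies $a\in I$ for every $q=p^e$. A local \emph{splinter} is a normal domain $R$, and it satisfies $IR^+\cap R=I$ for all ideals $I$ \cite[Lemmas 2.1.1 and 2.3.1]{DT23}.

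Perfectoid rings are those of \cite[Definition 3.5]{BMS18}. Let $O_\infty$ be the $p$-adic completion of $O[\zeta^{1/p^\infty}]$, so that $O_\infty[1/p]$ is a perfectoid field. An $O_\infty$-module is \emph{almost zero} if it is killed by the maximal ideal of $O_\infty$. In particular, such a module is killed by $\pi$. An \emph{almost isomorphism} is a map with almost zero kernel and cokernel. We need the following results.

\begin{theorem}\label{thm:facts}
Let $B$ be a perfectoid ring.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{f:basic} \cite[\S2.1.3, Corollary 2.1.6, Proposition 2.1.11]{CS24} The ring $B$ is reduced, and $B/B[p^\infty]$ is perfectoid. So are the $p$-adic completions of $B[1/h]$ for $h\in B$, and of $B/(g_1^{1/p^\infty},\dots,g_c^{1/p^\infty})$ for elements $g_i$ with compatible $p$-power roots.
\item\label{f:andre} \textup{(Andr\'e's flatness lemma \cite[Theorem 7.14]{BS22})} There is a perfectoid $B$-algebra $B'$ in which every monic polynomial has a root, such that $B/p^n\to B'/p^n$ is faithfully flat for all $n$.
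\item\label{f:tate} \cite[Lemma 3.21]{BMS18} If $B$ is a $p$-torsion free $O_\infty$-algebra, then $B[1/p]$ is a perfectoid $O_\infty[1/p]$-algebra and $B\to B[1/p]^\circ$ is an almost isomorphism.
\item\label{f:acyclic} \cite[Proposition 7.13]{Sch12} If $\mathcal Y$ is an affinoid perfectoid space over $O_\infty[1/p]$, then $\cO^+(\mathcal Y)\to R\Gamma(\mathcal Y_\et,\cO^+)$ is an almost isomorphism on cohomology.
\item\label{f:plus} \cite[Example 3.8(2)]{BIM19}, \cite[Theorem 1.1]{Bha21} If $(Q,\fq)$ is a complete local domain of mixed characteristic $(0,p)$, then the $p$-adic completion of $Q^+$ is perfectoid and $H^i_\fq(Q^+)=0$ for $i<\dim Q$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:local}
Let $(R,\fm)$ be a local ring of dimension $d$ and residue characteristic $p$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{l:complete} \cite[Lemma 4.8]{BMP24} $R$ is perfectoid pure if and only if $\widehat R$ is.
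\item\label{l:splinter} \cite[Theorem 5.6]{BDSW25} If $R$ is a splinter of mixed characteristic, then it is perfectoid pure.
\item\label{l:deform} \cite[Lemma 3.2]{BDSW25} If $R$ is a Gorenstein domain, $H^{d-1}_\fm(R^+)=0$, and $R/fR$ is a splinter for some $0\neq f\in\fm$, then $R$ is a splinter.
\item\label{l:tight} \cite[Theorem 1.5]{Hun96}, \cite[Remark 2.4.1]{DT23} If $R$ is Gorenstein of characteristic $p$ and the ideal generated by some system of parameters is tightly closed, then $R$ is weakly $F$-regular, and hence a splinter.
\end{enumerate}
\end{theorem}

\section{An \'etale obstruction to perfectoid purity}

Let $V$ be an $O$-scheme of finite type. Write $V_0$ for its special fiber, $\widehat V$ for its $\pi$-adic completion, and $V_\eta$ for the adic generic fiber of $\widehat V$. An \'etale $V_0$-scheme lifts uniquely to a formal scheme \'etale over $\widehat V$, whose generic fiber is \'etale over $V_\eta$. This defines the specialization morphism of ringed sites \cite[\S3.5]{Hub96}
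\[
\lambda\colon(V_{\eta,\et},\cO^+)\longrightarrow(V_{0,\et},\cO_{\widehat V}),
\]
which is functorial in $V$.

Suppose that $V$ is open in $\Spec A$, where $A$ is a finitely generated $O$-algebra. Let $M$ be a power of $p$ lying in $\pi^2O$. The map of \'etale sheaves of rings $\Z/M\to\cO_{\widehat V}/\pi^2$ induces a map
\[
H^i(V_0,\Z/M)\longrightarrow H^i(V,A/\pi^2A),\qquad\xi\longmapsto[\xi].
\]

\begin{proposition}\label{prop:obstruction}
Let $\xi\in H^i(V_0,\Z/M)$ satisfy $\lambda^*\xi=0$ in $H^i(V_\eta,\Z/M)$. Then $\pi[\xi]$ maps to zero in $H^i(V,B/\pi^2B)$ for every perfectoid $A$-algebra $B$.
\end{proposition}

\begin{proof}
Cover $V$ by finitely many open sets $\Spec A[1/h_a]$, and put $h_J=\prod_{a\in J}h_a$ for each nonempty set $J$ of indices. The groups $H^i(V,-)$ are computed by the \v Cech complex of this cover.

Let $B'$ be as in Theorem \ref{thm:facts}\ref{f:andre}. By faithful flatness, $H^i(V,B/\pi^2B)$ injects into $H^i(V,B'/\pi^2B')$, so we may replace $B$ by $B'$. Since $O[\zeta^{1/p^n}]=O[t]/(t^{p^n}-\zeta)$, a choice of compatible $p$-power roots of $\zeta$ in $B$ makes $B$ an $O_\infty$-algebra. We will show that the image of $[\xi]$ is killed by the maximal ideal of $O_\infty$. As $B$ is reduced, $B[p^\infty]$ is killed by $\sqrt{pB}$, and is therefore almost zero. By Theorem \ref{thm:facts}\ref{f:basic} we may thus assume that $B$ is $p$-torsion free.

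By Theorem \ref{thm:facts}\ref{f:tate}, $\Spa(B[1/p],B[1/p]^\circ)$ is an affinoid perfectoid space. Let $\cV_J$ be its rational subset $\{|h_J|\geq1\}$, and let $\cV$ be the union of these subsets. The $h_a$ are power bounded, so $\cV_J=\bigcap_{a\in J}\cV_{\{a\}}$. If $B_J$ denotes the $p$-adic completion of $B[1/h_J]$, then
\[
\cO(\cV_J)=B_J[1/p]\qquad\text{and}\qquad B_J\subseteq\cO^+(\cV_J)\subseteq B_J[1/p]^\circ.
\]
The ring $B_J$ is perfectoid and $p$-torsion free. Parts \ref{f:tate} and \ref{f:acyclic} of Theorem \ref{thm:facts} therefore show that
\[
(B/\pi^2B)[1/h_J]=B_J/\pi^2B_J\longrightarrow R\Gamma(\cV_{J,\et},\cO^+/\pi^2)
\]
is an almost isomorphism on cohomology. The \v Cech spectral sequence then gives an almost isomorphism
\[
\alpha\colon H^i(V,B/\pi^2B)\longrightarrow H^i(\cV_\et,\cO^+/\pi^2).
\]

The map $A\to B$ induces $\cV\to V_\eta$. Composing with $\lambda$, we get a morphism of ringed sites $\mu\colon(\cV_\et,\cO^+)\to(V_{0,\et},\cO_{\widehat V})$. Comparing \v Cech complexes, we see that pullback along $\mu$ is the composite
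\[
H^i(V,A/\pi^2A)\longrightarrow H^i(V,B/\pi^2B)\xrightarrow{\ \alpha\ }H^i(\cV_\et,\cO^+/\pi^2).
\]
On the other hand, the pullback of $[\xi]$ is the image of $\mu^*\xi\in H^i(\cV,\Z/M)$ under $\Z/M\to\cO^+/\pi^2$. We have $\mu^*\xi=0$ because $\mu$ factors through $\lambda$. Hence the image of $[\xi]$ in $H^i(V,B/\pi^2B)$ lies in $\ker\alpha$, which is almost zero.
\end{proof}

\section{A twisted lift of a quartic surface}

We now produce classes to which Proposition \ref{prop:obstruction} applies. Fix a smooth quartic surface $X_0\subseteq\PP^3_k$, with homogeneous coordinates $z_0,\dots,z_3$, and a class $x\in H^2(X_0,\Z/N)$. The aim of this section is the following.

\begin{theorem}\label{thm:lift}
There are a smooth projective $O$-scheme $X$ with special fiber $X_0$ and an ample line bundle $L$ on $X$ lifting $\cO_{X_0}(N)$ with the following property. If $U=\Spec_X\bigoplus_{n\in\Z}L^n$, then the pullback of $x$ to $U_0$ is killed by $\lambda^*\colon H^2(U_0,\Z/N)\to H^2(U_\eta,\Z/N)$.
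\end{theorem}

Recall that $\omega_{X_0}$ is trivial, that $H^2(X_0,\cO_{X_0})$ is one-dimensional, and that $H^1(X_0,\cO(n))=0$ for all $n\in\Z$. The next lemma is standard; we give the proof to make clear that $p=2$ is allowed.

\begin{lemma}\label{lem:quartic}
We have $H^2(X_0,T_{X_0})=0$. Cup product with $c_1(\cO(1))\in H^1(X_0,\Omega^1_{X_0})$ is a surjection $H^1(X_0,T_{X_0})\to H^2(X_0,\cO_{X_0})$.
\end{lemma}

\begin{proof}
Consider the exact sequences
\[
0\to\Omega^1_{\PP^3}(-4)\to\Omega^1_{\PP^3}\to\Omega^1_{\PP^3}|_{X_0}\to0,\qquad
0\to\cO_{X_0}(-4)\to\Omega^1_{\PP^3}|_{X_0}\to\Omega^1_{X_0}\to0.
\]
The groups $H^0(\Omega^1_{\PP^3})$, $H^1(\Omega^1_{\PP^3}(-4))$ and $H^1(\cO_{X_0}(-4))$ vanish. So $H^0(\Omega^1_{X_0})=0$, and $H^1(\Omega^1_{\PP^3})\to H^1(\Omega^1_{X_0})$ is injective. In particular $c_1(\cO(1))\neq0$ on $X_0$. Both assertions follow by Serre duality.
\end{proof}

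\'Etale cohomology of $X_0$ agrees with \v Cech cohomology \cite[Theorem III.2.17]{Mil80}. So there is a finite family of \'etale maps $Y_i\to X_0$ covering $X_0$ on which $x$ is represented by a cocycle of locally constant functions $x_{ijl}\colon Y_{ijl}\to\Z/N$. Here multiple indices denote fiber products over $X_0$. After refining, each $Y_i$ is affine and maps into a standard chart $\{z_{a(i)}\neq0\}$. All the fiber products are then affine, so this covering computes coherent cohomology. Put $\bar g_{ij}=z_{a(j)}/z_{a(i)}$; this cocycle defines $\cO(1)$. The covering lifts uniquely to any infinitesimal or formal lift of $X_0$, and we use the same names for the lifted covering.

\begin{lemma}\label{lem:twisted}
There are a smooth formal lift $\mathfrak X$ of $X_0$ over $O$ and units $g_{ij}\in\cO_{\mathfrak X}(Y_{ij})$ lifting $\bar g_{ij}$ such that
\begin{equation}\label{eq:twist}
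g_{ij}\,g_{jl}\,g_{il}^{-1}=\zeta^{x_{ijl}}\quad\text{on }Y_{ijl}.
\end{equation}
\end{lemma}

\begin{proof}
We construct compatible solutions over $O/\pi^n$ by induction on $n$. For $n=1$ we take $X_0$ and $\bar g_{ij}$, since $\zeta\equiv1\pmod\pi$.

Suppose that a solution $(X_n,g_{ij})$ over $O/\pi^n$ is given. As $H^2(X_0,T_{X_0})=0$, there is a smooth lift $X'$ of $X_n$ over $O/\pi^{n+1}$. Lift each $g_{ij}$ to a unit $g'_{ij}\in\cO_{X'}(Y_{ij})$. Then
\[
g'_{ij}\,g'_{jl}\,(g'_{il})^{-1}=\zeta^{x_{ijl}}(1+\pi^ne_{ijl})
\]
for a unique cochain $e$ with values in $\cO_{X_0}$. It is a cocycle because $(x_{ijl})$ is one.

Let $v=(v_{ab})$ be a $1$-cocycle of $T_{X_0}$ for the covering by standard charts. Reglue the charts of $X'$ to get another lift $X''$ of $X_n$, by declaring that a function with expression $\varphi$ in chart $b$ has expression $\varphi+\pi^nv_{ab}(\varphi)$ in chart $a$. Derivations extend uniquely along \'etale maps, so the same rule describes functions on \'etale $X''$-schemes. Let $g''_{ij}\in\cO_{X''}(Y_{ij})$ be the unit with expression $g'_{ij}$ in chart $a(i)$. On $Y_{ijl}$, the expressions of $g''_{ij}$, $g''_{il}$ and $g''_{jl}$ in chart $a(i)$ are
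\[
g'_{ij},\qquad g'_{il},\qquad\text{and}\qquad g'_{jl}\bigl(1+\pi^n\langle v_{a(i)a(j)},\dlog\bar g_{jl}\rangle\bigr).
\]
Passing from $(X',g')$ to $(X'',g'')$ therefore replaces $e$ by $e+v\cup\dlog\bar g$.

The cocycle $\dlog\bar g$ represents $c_1(\cO(1))$ up to sign. By Lemma \ref{lem:quartic} we can choose $v$ so that $e+v\cup\dlog\bar g$ is the coboundary of a cochain $(b_{ij})$. Then $X''$ and the units $g''_{ij}(1-\pi^nb_{ij})$ satisfy \eqref{eq:twist}, and they reduce to the given solution modulo $\pi^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
By \eqref{eq:twist}, $(g_{ij}^N)$ is a cocycle. By \'etale descent modulo each power of $\pi$, it defines a line bundle on $\mathfrak X$ with generators $t_i$ over $Y_i$ satisfying $t_j=g_{ij}^Nt_i$. This bundle lifts the ample bundle $\cO_{X_0}(N)$. By Grothendieck's algebraization theorem, $\mathfrak X$ and this bundle arise by completion from a smooth projective $O$-scheme $X$ and an ample line bundle $L$.

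Each $t_i$ is an invertible function on $\widehat U\times_{\mathfrak X}Y_i$. Let $Z_i$ be the finite \'etale cover of the generic fiber of this formal scheme obtained by adjoining an $N$th root $s_i$ of $t_i$. The $Z_i$ form an \'etale covering of $U_\eta$, on which the pullback of $x$ is represented by $(x_{ijl})$. On $Z_i\times_{U_\eta}Z_j$ we have
\[
(g_{ij}s_is_j^{-1})^N=g_{ij}^Nt_it_j^{-1}=1.
\]
On $U_\eta$, the map $\Z/N\to\mu_N$ sending $1$ to $\zeta$ is an isomorphism. So $g_{ij}s_is_j^{-1}=\zeta^{y_{ij}}$ for unique sections $y_{ij}$ of $\Z/N$. Now \eqref{eq:twist} gives $y_{ij}+y_{jl}-y_{il}=x_{ijl}$, so the pullback of $x$ to $U_\eta$ is zero.
\end{proof}

\section{A countable precompletion}

For Theorem \ref{thm:B} we need a variant of \cite[Theorem 4.1]{BDSW25} with $\pi$ in place of $p$; see also \cite{DJLPR07}. The method is Heitmann's. Our residue field is countable, which allows a short complete proof.

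\begin{theorem}\label{thm:precompletion}
Let $(T,\fn)$ be a complete local domain containing $O$, with countable residue field, in which $\pi$ is a prime element. Let $\fp\neq\fn$ be a prime ideal containing $\pi$. Then $T$ has a local subring $(D,\fn\cap D)$ containing $\pi$ such that $\widehat D=T$ and $\fp\cap D=\pi D$.
\end{theorem}

We keep this notation for the rest of the section.

\begin{definition}
A subfield $K\subseteq\Frac T$ is \emph{admissible} if it is countable, it contains $\pi$, and each of its nonzero elements has the form $\pi^eu$ with $e\in\Z$ and $u\in T_\fp^\times$.
\end{definition}

The field $\mathbb Q(\zeta)$ is admissible, as is the union of an increasing sequence of admissible fields. Since $\pi$ is a prime element of $T$ lying in $\fp$, we have $\pi^eT_\fp\cap T=\pi^eT$ for $e\geq0$. So if $K$ is admissible, then
\begin{equation}\label{eq:factor}
\text{every nonzero element of $K\cap T$ equals $\pi^eu$ with $e\geq0$ and $u\in(K\cap T)\setminus\fp$.}
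\end{equation}

\begin{lemma}\label{lem:enlarge}
Let $K$ be admissible.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $t\in T$ and $a\in T\setminus\fp$, there is $s\in T$ such that $K(t+as)$ is admissible.
\item If $c,a_1,\dots,a_n\in K\cap T$ and $c\in(a_1,\dots,a_n)T$, then $c\in(a_1,\dots,a_n)(K'\cap T)$ for some admissible $K'\supseteq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The ring $K\cap T_\fp$ is a discrete valuation ring with uniformizer $\pi$. Its residue field $\kappa$ is a countable subfield of $\Frac(T/\fp)$. The complete local domain $T/\fp$ has positive dimension, so it is uncountable. Hence we can choose $s$ so that the image of $t'=t+as$ in $T/\fp$ is transcendental over $\kappa$. A nonzero polynomial over $K$ is a power of $\pi$ times a polynomial $G$ over $K\cap T_\fp$ with nonzero reduction, and then $G(t')\in T_\fp^\times$. So $K(t')$ is admissible.

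(ii) We may assume that $n\geq1$ and that all $a_i$ are nonzero. Divide $c$ and the $a_i$ by the largest power of $\pi$ dividing all the $a_i$. By \eqref{eq:factor} we may then assume $a_1\notin\fp$. Write $c=\sum a_it_i$ with $t_i\in T$. Applying (i) repeatedly, choose $t_i'=t_i+a_1s_i$ for $2\leq i\leq n$ so that $K'=K(t_2',\dots,t_n')$ is admissible. Put $t_1'=t_1-\sum_{i\geq2}a_is_i$. Then $c=\sum a_it_i'$, and this equation also shows that $t_1'\in K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precompletion}]
The set $T/\fn^2$ is countable. Fix $a\in\fn^2\setminus\fp$. Starting from $\mathbb Q(\zeta)$, apply Lemma \ref{lem:enlarge}(i) in turn to a representative of each class in $T/\fn^2$. The union is an admissible field $K_1$ for which $K_1\cap T\to T/\fn^2$ is onto. Given $K_j$, apply Lemma \ref{lem:enlarge}(ii) in turn to the countably many tuples $(c,a_1,\dots,a_n)$ from $K_j\cap T$ with $c\in(a_1,\dots,a_n)T$, and call the union $K_{j+1}$.

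Let $K=\bigcup_jK_j$ and $D=K\cap T$. Then $D$ is quasi-local with maximal ideal $\fn\cap D$, it surjects onto $T/\fn^2$, and $IT\cap D=I$ for each finitely generated ideal $I$ of $D$. By \cite[Proposition 1]{Hei93}, these conditions imply that $D$ is noetherian with completion $T$. Finally, $\fp\cap D=\pi D$ by \eqref{eq:factor}.
\end{proof}

\section{Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

For a quartic form $G$, the ring $P=k[z_0,\dots,z_3]/(G)$ is $F$-pure exactly when $(z_0z_1z_2z_3)^{p-1}$ occurs in $G^{p-1}$, by Fedder's criterion \cite{Fed83}. This is a nonempty open condition on $G$, and so is smoothness of $X_0=\operatorname{Proj}P$. Fix $G$ satisfying both.

\begin{lemma}\label{lem:classes}
There are classes $x_n\in H^2(X_0,\Z/p^n)$ for $n\geq1$, compatible under reduction, such that the image $\bar x$ of $x_1$ in $H^2(X_0,\cO_{X_0})$ is nonzero.
\end{lemma}

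\begin{proof}
The line $H^2(X_0,\cO_{X_0})$ is the degree zero part of $H^3_{P_+}(P)$, so the Frobenius $F$ acts injectively on it. As $k$ is algebraically closed, $F-1$ is surjective on this line and has nonzero kernel. The Artin--Schreier sequence gives $x_1$ and shows that $H^3(X_0,\Z/p)=0$. The latter implies that each map $H^2(X_0,\Z/p^{n+1})\to H^2(X_0,\Z/p^n)$ is surjective.
\end{proof}

Let $X$, $L$ and $U$ be given by Theorem \ref{thm:lift} for the class $x=x_m$, where $N=p^m$. Let
\[
S=\bigoplus_{n\geq0}H^0(X,L^n).
\]
This is a flat finitely generated $O$-algebra, and $U$ is the complement of the zero locus of $S_+$ in $\Spec S$. Theorem \ref{thm:A} follows from the next result: take $r=1$ and any $N>2$ for the first assertion, and $r=N=2$ for the second.

\begin{theorem}\label{thm:example}
Let $r\geq1$ satisfy $N^r>2$. Let $A=S\otimes_O\cdots\otimes_OS$, with $r$ factors, and let $R$ be the completion of $A$ at the maximal ideal $\fm=(\pi,A_+)$. Then $R$ is an $O$-flat normal Gorenstein domain of dimension $3r+1$, the ring $R/\pi R$ is an $F$-pure normal domain, and $R$ is not perfectoid pure.
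\end{theorem}

\begin{proof}
Since $H^1(X_0,\cO(n))=0$ for all $n$, we have $H^1(X,L^n)=0$ for all $n\in\Z$, and each $H^2(X,L^n)$ is a free $O$-module. It follows that $S/\pi S$ is the Veronese subring $P^{(N)}$.

The ring $P$ is a three-dimensional $F$-pure normal hypersurface domain with $\omega_P\cong P$ as graded modules. It is finite over its direct summand $P^{(N)}$, so $P^{(N)}$ is an $F$-pure normal Cohen--Macaulay domain. It is Gorenstein because $\omega_{P^{(N)}}=(\omega_P)^{(N)}\cong P^{(N)}$ \cite[Corollary 3.1.3]{GW78}. These properties pass to tensor powers over the algebraically closed field $k$ and, by excellence, to their complete local rings. So $R/\pi R$ is an $F$-pure normal Gorenstein domain of dimension $3r$. As $\pi$ is a nonzero divisor, $R$ is a normal Gorenstein domain of dimension $3r+1$.

Let $V=U\times_O\cdots\times_OU\subseteq\Spec A$. We first compute its top cohomology. Lift a homogeneous system of parameters of $P^{(N)}$ to homogeneous elements $f_1,f_2,f_3\in S$. They have no common zero on $X_0$, hence none on the proper $O$-scheme $X$. So the sets $\Spec S[1/f_j]$ cover $U$. Let $C$ be the alternating \v Cech complex of $\cO_U$ for this cover. It consists of flat $S$-modules in degrees $0,1,2$. For each $A$-module $E$, the complex $C^{\otimes_Or}\otimes_AE$ computes the cohomology of $E$ on $V$. By right exactness of tensor products,
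\begin{equation}\label{eq:top}
H^{2r}(V,E)=H\otimes_AE,\qquad\text{where } H=H^2(U,\cO_U)^{\otimes_Or}.
\end{equation}
Moreover $H^2(U,\cO_U)=\bigoplus_{n\in\Z}H^2(X,L^n)=H^3_{S_+}(S)$. Hence $H$ is free over $O$, and every element of $H/\pi^2H$ is killed by a power of $\fm$. In particular $H/\pi^2H$ is an $R$-module.

Put $M=N^r$. We have $M\in\pi^2O$: if $N>2$ then $p\in\pi^2O$, and if $N=2$ then $\pi=2$ and $r\geq2$. Let $\xi_j\in H^2(V_0,\Z/M)$ be the pullback of $x_{mr}$ along the $j$th projection $V_0\to U_0\to X_0$, and set
\[
\xi=\xi_1\cup\cdots\cup\xi_r\in H^{2r}(V_0,\Z/M).
\]
By Theorem \ref{thm:lift}, each $\lambda^*\xi_j$ maps to zero in $H^2(V_\eta,\Z/N)$. It therefore comes from $H^2(V_\eta,N\Z/M\Z)$. The multiplication map $(N\Z/M\Z)^{\otimes r}\to\Z/M$ is zero, so $\lambda^*\xi=0$.

Now consider $[\xi]\in H^{2r}(V,A/\pi^2A)=H/\pi^2H$. By the K\"unneth formula, its image in $H/\pi H=H^2(U_0,\cO_{U_0})^{\otimes_kr}$ is $\bar x\otimes\cdots\otimes\bar x$. This is nonzero, because $H^2(X_0,\cO_{X_0})$ is the degree zero summand of $H^2(U_0,\cO_{U_0})$. Since $H$ is free over $O$, we conclude that $\pi[\xi]\neq0$.

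Let $B$ be any perfectoid $R$-algebra. By Proposition \ref{prop:obstruction} and \eqref{eq:top}, the nonzero element $\pi[\xi]$ lies in the kernel of
\[
H/\pi^2H\longrightarrow(H/\pi^2H)\otimes_AB=(H/\pi^2H)\otimes_RB.
\]
Thus $R\to B$ is not pure.
\end{proof}

\begin{remark}
Section rings of K3 surfaces are studied in \cite{IY26} in connection with the a priori weaker property of lim-perfectoid purity. According to \cite[Theorem A]{IY26}, that property of the section ring depends only on $X$, whereas the obstruction above is created by the polarization $L$. We use nothing from that paper and prove nothing about lim-perfectoid purity. We do expect Proposition \ref{prop:obstruction} to extend to the absolute perfectoidization, so our examples should be tested against that statement.
\end{remark}

We turn to Theorem \ref{thm:B}, which follows from the next result with the same choices of $N$ and $r$.

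\begin{theorem}\label{thm:nonexcellent}
Let $R$ be as in Theorem \ref{thm:example}. There is a normal Gorenstein local domain $(D,\fm_D)$ of mixed characteristic and dimension $d=3r+2$, with $\pi\in D$ and $\widehat D=R\llbracket w\rrbracket$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $D/\pi D$ is weakly $F$-regular and analytically normal;
\item $D$ is neither perfectoid pure nor a splinter;
\item $H^{d-1}_{\fm_D}(D^+)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:precompletion} to $T=R\llbracket w\rrbracket$ and $\fp=\fm T$. The resulting ring $D$ is normal and Gorenstein because its completion is. Write $\bar R=R/\pi R$ and $\bar D=D/\pi D$. The completion of $\bar D$ is the normal domain $\bar T=\bar R\llbracket w\rrbracket$. Since $\fp\cap D=\pi D$, every nonzero element of $\bar D$ is a power series with at least one unit coefficient.

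For (i) we argue as in \cite{LR01} and \cite[Theorem 5.2]{BDSW25}. Let $I\subseteq\bar R$ be generated by a system of parameters, and let $\delta\in\bar R$ generate the socle of $\bar R/I$. Put $J=(I,w)\bar T\cap\bar D$. Then $J\bar T=(I,w)\bar T$, so $J$ is generated by a system of parameters and $\bar D/J=\bar R/I$. Choose $\delta'\in\bar D$ congruent to $\delta$ modulo $J\bar T$. If $J$ is not tightly closed, its tight closure contains $\delta'$. Then there is a nonzero $c=\sum c_jw^j\in\bar D$ such that
\[
c\,\delta^q\in(I^{[q]},w^q)\bar T\qquad\text{for all large }q=p^e.
\]
Choose $j$ with $c_j$ a unit, and take $q>j$. Comparing coefficients of $w^j$ gives $\delta^q\in I^{[q]}$, contrary to the $F$-purity of $\bar R$. So $J$ is tightly closed. By Theorem \ref{thm:local}\ref{l:tight}, $\bar D$ is weakly $F$-regular and a splinter.

If $D$ were perfectoid pure, then $T$ would be as well, by Theorem \ref{thm:local}\ref{l:complete}. So would $R$, because $R\to T$ is pure. This contradicts Theorem \ref{thm:example}. Now Theorem \ref{thm:local}\ref{l:splinter} shows that $D$ is not a splinter, and Theorem \ref{thm:local}\ref{l:deform} gives (iii).
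\end{proof}

It remains to prove Theorem \ref{thm:C}. Its first case is contained in the following statement. The proof adapts the deformation arguments of \cite{Fed83} and \cite[Lemma 3.2]{BDSW25}. A related expectation, for hypersurfaces in splinters, is recorded in \cite[Section 2]{BJP25}.

\begin{theorem}\label{thm:positive}
Let $(R,\fm)$ be a complete Gorenstein local ring, and let $f\in\fm$ be a nonzero divisor such that $R/fR$ is $F$-pure of characteristic $p$. Suppose that $R=Q/I$, where $(Q,\fq)$ is a complete local domain of mixed characteristic, and that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sqrt I=\sqrt{(g_1,\dots,g_c)}$ for some $g_1,\dots,g_c\in I$, where $c=\dim Q-\dim R$;
\item $Q\to R/fR$ factors through a quotient $\bar Q$ of $Q$ which is a splinter of characteristic $p$.
\end{enumerate}
Then $R$ is perfectoid pure.
\end{theorem}

\begin{proof}
Let $y_1=f,y_2,\dots,y_d$ be a system of parameters of $R$, and let $\delta$ generate the socle of $R/(y)$. Lift these elements to $Q$, so that $g,y$ is a system of parameters of $Q$. Exponents on the sequences $g$ and $y$ are applied termwise below. Choose compatible $p$-power roots of the $g_i$ in $Q^+$, and let $B$ be the $p$-adic completion of $Q^+/(g^{1/p^\infty})$. By parts \ref{f:basic} and \ref{f:plus} of Theorem \ref{thm:facts}, $B$ is perfectoid and reduced. Hence $IB=0$ by (a), and $B$ is an $R$-algebra.

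Suppose that $R\to B$ is not pure. Then the socle of $H^d_\fm(R)$ dies in $H^d_\fm(B)$. This means that $(y_1\cdots y_d)^{t-1}\delta\in(y^t)B$ for some $t\geq1$. The ideal $(g,y^t)Q$ contains a power of $p$, so $B/(y^t)B=Q^+/(g^{1/p^\infty},y^t)$. Thus for some $q=p^e$ we have
\begin{equation}\label{eq:relation}
(y_1\cdots y_d)^{t-1}\delta\in(g^{1/q},y^t)Q^+.
\end{equation}

Let $u$ be the sequence $g^{1/q},y$, which has length $n=\dim Q$. By Theorem \ref{thm:facts}\ref{f:plus}, $R\Gamma_{(u)}(Q^+)=H^n_\fq(Q^+)[-n]$. The cohomological Koszul complex $K^\bullet(u;Q^+)$ is unchanged by $R\Gamma_{(u)}$, so it is quasi-isomorphic to $K^\bullet(u;H^n_\fq(Q^+))[-n]$. In degree $n$, this says that the natural map $Q^+/(u)\to H^n_\fq(Q^+)$ is an isomorphism onto the submodule annihilated by $u$. By \eqref{eq:relation}, this map kills $\delta$. Therefore $\delta\in(g^{1/q},y)Q^+$.

By lying over, $Q\to\bar Q$ extends to a map $Q^+\to\bar Q^+$. Apply this map and take $q$th powers. Since $\bar Q$ is a splinter of characteristic $p$, we get
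\[
\delta^q\in(g,y^q)\bar Q^+\cap\bar Q=(g,y^q)\bar Q.
\]
In $R/fR$ this reads $\delta^q\in(y_2,\dots,y_d)^{[q]}$. By $F$-purity $\delta\in(y)R$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:codim3}
Let $(R,\fm,\kappa)$ be a Gorenstein local ring with $\edim R-\dim R\leq3$. If $R/fR$ is $F$-pure of characteristic $p$ for some nonzero divisor $f\in\fm$, then $R$ is perfectoid pure.
\end{corollary}

\begin{proof}
The hypotheses pass to $\widehat R$, so by Theorem \ref{thm:local}\ref{l:complete} we may assume that $R$ is complete. Let $\Lambda$ be a Cohen ring for $\kappa$ and let $e=\edim R$. Map $Q_0=\Lambda\llbracket t_1,\dots,t_e\rrbracket$ onto $R$ by sending the $t_i$ to generators of $\fm$. The kernel contains an element $h=p-\sum b_it_i$. Then $Q_0/(h)$ is regular of dimension $e$, and $R$ is its quotient by an ideal $I'$ of height at most three.

If $I'$ is generated by a regular sequence, apply Theorem \ref{thm:positive} with $Q=Q_0$ and $\bar Q=Q_0/pQ_0$. Otherwise $I'$ has height three, since Gorenstein ideals of height at most two in a regular local ring are complete intersections. By \cite[Theorem 2.1]{BE77}, $I'$ is generated by the submaximal Pfaffians of an alternating matrix of odd size $n$ with entries in the maximal ideal. Lift the entries above the diagonal to $a_{ij}\in Q_0$. Let $Z=(Z_{ij})$ be a generic alternating matrix of size $n$, and put
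\[
Q=Q_0\llbracket Z_{ij}:i<j\rrbracket/\operatorname{Pf}_{n-1}(Z).
\]

The ring $\F_p[Z]/\operatorname{Pf}_{n-1}(Z)$ is Gorenstein of codimension three, resolved by the Buchsbaum--Eisenbud complex \cite{BE77}, and it is $F$-rational \cite{Bae01}. Its map to $Q/pQ$ is a regular map of excellent rings, so $Q/pQ$ is Gorenstein and $F$-rational \cite[Theorem 3.1]{Vel95}. By Theorem \ref{thm:local}\ref{l:tight} it is a splinter, and in particular a domain. The Buchsbaum--Eisenbud complex over $Q_0\llbracket Z\rrbracket$ is acyclic modulo $p$, so its cokernel $Q$ is $p$-torsion free. Hence $Q$ is a domain of mixed characteristic and of dimension $e+1+\binom n2-3$.

Finally, $R$ is the quotient of $Q$ by $h$ and the elements $Z_{ij}-a_{ij}$. Their number is $1+\binom n2=\dim Q-\dim R$. So Theorem \ref{thm:positive} applies with $\bar Q=Q/pQ$.
\end{proof}

\end{document}
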